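\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\pb}{\bar{\mathfrak p}}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}

\begin{document}

\title[$p$-adic zeta functions of prehomogeneous vector spaces]
{On the $p$-adic interpolation of certain Sato--Shintani zeta functions and
applications to rings of rank three, four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11S90 (11M41, 11F67, 11R23)}

\begin{abstract}
We construct $p$-adic zeta functions for reductive prehomogeneous vector spaces with finite
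generic stabilizer over an imaginary quadratic field in which $p\geq 5$ splits. They are
integral measures, and they interpolate all the critical values of the Sato--Shintani zeta
functions twisted by algebraic Hecke characters. No Euler product and no auxiliary smoothing
factor are involved. We deduce that at each critical point, the central one included, all but
finitely many twists in a $\Z_p$-tower are nonzero. The results apply to the zeta functions
which count cubic, quartic and quintic rings over any number field containing an imaginary
quadratic field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of results}
\label{sec:intro}

Let $K\subset\C$ be an imaginary quadratic field, and let $(G,V)$ be a reductive
prehomogeneous vector space over $K$ with finite generic stabilizer. Its zeta function, in
the sense of Sato and Shintani \cite{SS}, is a Dirichlet series which counts integral orbits by
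their discriminant. We show that its twists by algebraic Hecke characters of $K$ are
interpolated, at all critical points, by a $p$-adic measure; see Theorem~\ref{thm:measure}.
When $G={\rm GL}_1$ this is the measure of Katz \cite{Katz}. As a consequence we obtain a
nonvanishing theorem for twisted critical values; see Theorem~\ref{thm:twists}.

The examples of most interest are the spaces of binary cubic forms, of pairs of ternary
quadratic forms, and of quadruples of alternating $5\times5$ matrices, whose orbits parametrize
rings of rank $3$, $4$ and $5$. They are the subject of Theorem~\ref{thm:rings}. Their zeta
functions have been studied analytically since Shintani \cite{Shintani}; see Wright
\cite{Wright}, Yukie \cite{Yukie}, and Lee and Takloo-Bighash \cite{LT}. For many other spaces
the zeta function can be written in terms of classical $L$-functions, and its arithmetic can be
read off from theirs (Ibukiyama and Saito \cite{IS}). No such formula is known for these three,
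and Thorne \cite{Thorne} proved that the cubic zeta function over $\Q$ is not a finite sum of
Euler products. We know of no earlier $p$-adic interpolation for any of them.

Some notation is needed for the precise statements. Let $V=K^N$, with dual $V^\vee$. Let
$G\subset{\rm GL}(V)$ be a connected reductive $K$-group of dimension $N$ which contains the
scalars and has an open orbit in $V$. There are nonzero polynomials $P$ on $V$ and $P^\vee$ on
$V^\vee$, of degree $N$ and with coefficients in $K$, such that
$$
P(gx)=\det(g)P(x),\qquad P^\vee(g\xi)=\det(g)^{-1}P^\vee(\xi).
$$
Let $\Gamma\subset G(K)\cap{\rm SL}(V)$ be a torsion-free arithmetic subgroup of $G$. For a
$\Gamma$-invariant Schwartz function $\Phi$ on the finite ad\`elic points of $V$, and an integer
$k\geq1$, put
$$
Z(s,k,\Phi)=\sum_{x\in\Gamma\backslash V,\ P(x)\neq0}\Phi(x)\,\frac{\overline{P(x)}^{\,k}}{|P(x)|^{2s}},
\qquad {\rm Re}(s)\gg0.
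$$
The center of symmetry is $s=(k+1)/2$. As for Hecke $L$-functions, we call an integer $a$
{\it critical} if $1\leq a\leq k$, and we write $k=a+b$.

Let $p=\p\pb\geq5$ be a split prime, where $\p$ is determined by a fixed embedding
$\iota_p:\overline\Q\to\C_p$. Both $K_\p$ and $K_{\pb}$ are identified with $\Q_p$. Let $\U$ be
any $\Gamma$-stable compact open subset of
$$
\{(u,v)\in V^\vee_\p\times V_{\pb}\ :\ P^\vee(u)P(v)\neq0\}.
$$
Fix a $\Gamma$-invariant Schwartz function $\Phi^p$ away from $p$ whose values are algebraic
integers. To a locally constant function $\phi$ on $\U$, extended by zero, we attach
$\Phi_\phi=\Phi^p\otimes\F\phi$, where $\F$ is the Fourier transform in the variable $u$. We let
$\Omega\in\C^\times$ and the $p$-adic units $\Omega_p,\Omega_p'$ be the CM periods of $K$
(see \ref{sec:katz}). The role of the factor $(a-1)!$ in the classical theory is played by
$$
B_a=P^\vee(\partial)^{a-1}P^{a-1}\in K^\times .
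$$
We also need a constant $\Omega_G\in\pi^{(N-{\rm rk}\,G)/2}\,\overline\Q{}^\times$, which is computed
in Lemma~\ref{lem:gamma}. An {\it integral measure} is one with values in the ring of integers of
a finite extension of the completion of $\Q_p^{\rm ur}$.

\begin{thm}
\label{thm:measure}
There is an integral measure $\mu$ on $\U$ with the following property. Let
$\phi:\U\to\overline\Q$ be locally constant and $\Gamma$-invariant, and let $a\geq1$ and $b\geq0$
be integers. Then $Z(s,a+b,\Phi_\phi)$ is holomorphic at $s=a$, the number
$$
Z^{\rm alg}(a,b,\phi)=\frac{B_a\,\Omega_G\,\pi^{Nb}}{\Omega^{N(a+b)}}\,Z(a,a+b,\Phi_\phi)
$$
is algebraic, and
$$
\int_\U\phi(u,v)\,P^\vee(u)^{a-1}P(v)^b\,d\mu
\ =\ \Omega_p^{Na}\,\Omega_p'^{\,Nb}\ \iota_p\big(Z^{\rm alg}(a,b,\phi)\big).
$$
\end{thm}

In particular, these values satisfy Kummer congruences in $a$, $b$ and $\phi$. When $G$ is the
multiplicative group of an extension of $K$, the series are partial Hecke $L$-functions. That
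case was treated by Colmez \cite{Colmez} and Colmez and Schneps \cite{CS} under a hypothesis on
units, and in general by Kings and Sprang \cite{KS}, \cite{KS2}, who allow any CM field in place
of $K$. Liu \cite{Liu} has applied their classes to Rankin--Selberg $L$-functions. Our proof uses
the Eisenstein differential form of Bergeron, Charollois and Garc\'ia \cite{BCG} for
${\rm GL}_N$ over $K$, together with their observation that its integral over a simplicial cone is a
polynomial in Kronecker--Eisenstein series. Two further steps are required here.

\begin{enumerate}
\item The cycle attached to a number field is a compact torus. The cycle attached to $G$ is a
locally symmetric space, which is not compact in the three examples above. We deform it near
infinity into the set of degenerate hermitian forms, where the Eisenstein form vanishes.

\item Since Cassou-Nogu\`es \cite{CN}, integrality has usually been obtained by smoothing at an
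auxiliary prime; see Charollois and Dasgupta \cite{CD}, and \cite{BCG}. Without an Euler product,
such a modification need not change the series by a factor which can be divided out. We use no
auxiliary prime. Instead we let the decomposition into cones depend on the point of $\U$.
\end{enumerate}

The proof runs as follows. The zeta function is the integral of a theta series over
$\Gamma\backslash\X$, where $\X$ is the symmetric space of $G(\C)$. The real dimension of $\X$ is
$\dim G=N$, and this is exactly the degree of a closed theta form on the cone of all positive
hermitian forms on $V$. At a critical point the integrand is the restriction of this closed form,
so the integral does not change when the cycle is deformed. We deform it into finitely many cones
spanned by forms of rank one. The outcome is Theorem~\ref{thm:identity}. On each cone the integral
is a moment of a product of $N$ Katz measures, and the cones do not depend on $a$, $b$ or $\phi$.

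Our second theorem concerns twists. It holds for the primes which we call {\it good} in
\ref{sec:gauss}; these are all but finitely many of the split primes. For a pair
$\nu=(\nu_1,\nu_2)$ of characters of $\Z_p^\times$ of finite order, put
$$
\Phi_\nu(x)=\Phi^p(x)\,\nu_1(P(x_\p))\,\nu_2(P(x_{\pb}))
$$
if $x$ is integral at $p$ and $P(x)$ is a unit at $p$, and put $\Phi_\nu(x)=0$ otherwise.

\begin{thm}
\label{thm:twists}
Let $p$ be good, let $1\leq a\leq k$, and suppose that $Z(s,k,\Phi_\nu)$ is not identically zero.
Let $\rho$ run over the characters of $\Z_p^\times$ of $p$-power order.
\begin{enumerate}
\item For all but finitely many $\rho$ we have $Z(a,k,\Phi_{(\nu_1\rho,\,\nu_2)})\neq0$.
\item If the series $Z(s,k,\Phi_\nu)$ converges absolutely at $s=k$, as it does for large $k$, then
for all but finitely many $\rho$ we have $Z(a,k,\Phi_{(\nu_1\rho,\,\nu_2\rho)})\neq0$.
\end{enumerate}
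\end{thm}

The first family belongs to the $\Z_p$-extension of $K$ unramified outside $\p$, and the second to
the cyclotomic one. The principle that a bounded measure carries nonvanishing from the region of
convergence to the center is well known; see Dimitrov, Januszewski and Raghuram \cite{DJR}. Our
series may vanish in the region of convergence, so we replace the appeal to an Euler product by a
Fourier inversion.

We turn to the application. Let $F$ be a finite extension of $K$, and let $n\in\{3,4,5\}$. Let
$V_n(\OO_F)$ be the lattice which parametrizes rings of rank $n$, let $\Gamma_n$ be the group acting
on it, and let ${\rm Disc}$ be the discriminant; these are recalled in \ref{sec:spaces}. Put
$P=N_{F/K}\circ{\rm Disc}$. Let $\chi$ be a Hecke character of $K$ such that
$\chi((\alpha))=\bar\alpha^k$ for $\alpha\equiv1$ modulo its conductor. For $\rho$ as above, put
$$
\zeta_n(s,\chi,\rho)=\sum_{x\in\Gamma_n\backslash V_n(\OO_F)}
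\frac{\chi((P(x)))\ \rho(\iota_pP(x))}{|{\rm Stab}(x)|\ \, |N_{F/\Q}\,{\rm Disc}(x)|^{s}},
$$
where the sum is over those $x$ for which $P(x)$ is prime to $p$ and to the conductor of $\chi$.

\begin{thm}
\label{thm:rings}
For all but finitely many primes $p$ split in $K$, the following holds for every $\chi$ and every
integer $a$ with $1\leq a\leq k$. For all but finitely many $\rho$, the function
$\zeta_n(s,\chi,\rho)$ is holomorphic at $s=a$, and its value there is nonzero and transcendental.
If $k$ is odd, this applies to the central value.
\end{thm}

We do not treat primes which are inert or ramified in $K$, or spaces whose generic stabilizer has
positive dimension.

\section{Notation and preliminary results}
\label{sec:prelims}

\subsection{Test functions}
Let $\OO$ be the ring of integers of $K$, and $\A_f$ the ring of finite ad\`eles of $K$. The embedding
of $K$ in $K_\p=\Q_p$ is $\iota_p$, and its embedding in $K_{\pb}=\Q_p$ is
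$\alpha\mapsto\iota_p(\bar\alpha)$. Let $\psi$ be the standard additive character of the ad\`eles of
$K$. With ${\rm vol}(\Z_p^N)=1$, we put
$$
\F\phi(x_\p,x_{\pb})=\int_{V^\vee_\p}\phi(u,x_{\pb})\,\psi_\p(\langle u,x_\p\rangle)\,du .
$$
For a Schwartz function $\Phi$ on $V\otimes\A_f$, let $S\subset V$ and $\widehat S\subset V^\vee$ be
the sets of rational points in the supports of $\Phi$ and of its full Fourier transform. Each is a
finite union of cosets of a lattice. We say that $\Phi$ is {\it regular} if $P$ has no zero on $S$ and
$P^\vee$ has no zero on $\widehat S$. For $\Phi=\Phi_\phi$ we have
\begin{equation}
\label{eqn:support}
x\in S\ \Longrightarrow\ x_{\pb}\in{\rm pr}_2({\rm supp}\,\phi),\qquad
\xi\in\widehat S\ \Longrightarrow\ \xi_\p\in\pm\,{\rm pr}_1({\rm supp}\,\phi).
\end{equation}
Hence $\Phi_\phi$ is regular.

\subsection{Hermitian forms}
Let $\mathcal H$ be the cone of positive definite hermitian forms $h(x)=\sum h_{ij}x_i\bar x_j$ on
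$V_\C=\C^N$, with the action $(gh)(x)=h(g^{-1}x)$. We write $h^\vee$ for the dual form, and $\|h\|$ for
the largest of the eigenvalues of $h$ and their inverses. Define $y(h,x)\in V^\vee_\C$ by
$y_i=\sum_jh_{ij}\bar x_j$. Then
$$
\langle y(h,x),x\rangle=h(x),\qquad y(gh,gx)=g\,y(h,x).
$$
Fix a maximal compact subgroup $U$ of $G(\C)$, and a $U$-invariant $h_0\in\mathcal H$ of determinant
$1$. The group $G(\C)$ is stable under the adjoint $g\mapsto g^*$ for $h_0$. The orbit
$\X=G(\C)h_0\simeq G(\C)/U$ has real dimension $N$, and we orient it. Let $G_1$ be the identity
component of $G\cap{\rm SL}(V)$. Then $\X=\R_{>0}\times X$ with $X=G_1(\C)h_0$, and
$Y=\Gamma\backslash X$ is a complete oriented Riemannian manifold of dimension $N-1$. Since $\log\|h\|$
is comparable to the distance from $h_0$ at infinity, and balls grow at most exponentially, a
sufficiently negative power of $\|h\|$ is integrable on $X$.

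Up to a constant, $P(x)$ is the determinant of the map $A\mapsto Ax$ from ${\rm Lie}(G)$ to $V$. So the
open orbit is $\{P\neq0\}$; we call its points {\it nonsingular}. The antilinear bijection
$x\mapsto y(h_0,x)$ transforms $g$ into $(g^*)^{-1}$. Hence $V^\vee$ has an open orbit too, which gives
$P^\vee$, and comparing characters we find a constant $\kappa\neq0$ with
\begin{equation}
\label{eqn:kappa}
P^\vee(y(h,x))=\kappa\,\det(h)\,\overline{P(x)}\qquad(h\in\X).
\end{equation}

\begin{lemma}
\label{lem:reduction}
There are a closed set $\mathfrak F\subset X$ with $\Gamma\mathfrak F=X$, and a $\delta>0$, with the
following property. Given lattices in $V$ and $V^\vee$, we have $h(x)\gg\|h\|^\delta$ and
$h^\vee(\xi)\gg\|h\|^\delta$ for all $h\in\mathfrak F$ and all nonsingular $x$ and $\xi$ in these lattices.
\end{lemma}

\begin{proof}
Let $A$ be the identity component of the real points of a maximal $\Q$-split torus of
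${\rm Res}_{K/\Q}G_1$. By reduction theory \cite[\S\S12--13]{Borel} we may take
$\mathfrak F=\bigcup_ig_iA\,\mathcal C$, with finitely many $g_i\in G_1(K)$ and $\mathcal C\subset X$
compact. It is therefore enough to show that $|tx|\gg e^{\delta'|\log t|}$ for $t\in A$ and nonsingular
$x$ in a lattice. The weight spaces of $A$ are rational, so the nonzero weight components of $x$ are
bounded below.

We claim that every nonzero $\lambda\in{\rm Lie}(A)$ is positive on some weight which occurs in $x$.
If not, there is such a $\lambda$ which is a cocharacter, and $\lambda(t)x$ stays bounded as
$t\to\infty$. This is impossible because $g\mapsto gx$ is proper on $G_1(\C)$: the map
$G(\C)\to\{P\neq0\}$ is a finite covering, and the level sets of $P$ are closed. Only finitely many sets
of weights can occur, so the claim and the compactness of the unit sphere give $\delta'$. The same
argument applies to $V^\vee$.
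\end{proof}

\subsection{The Katz measure}
\label{sec:katz}
For a Schwartz function $f$ on $\A_f$ and integers $i,j\geq0$, put
$$
e(f;i,j)=\int_0^\infty\sum_{x\in K}f(x)\,\bar x^{\,i+j+1}e^{-t|x|^2}\,t^i\,dt .
$$
The integrand decreases rapidly at both ends. The number $e(f;i,j)$ is $i!$ times the value at $s=0$
of the Kronecker--Eisenstein series $\sum_{x\neq0}f(x)\bar x^jx^{-i-1}|x|^{-2s}$. Choose $\Omega$ so
that $\Omega\OO$ is the period lattice of a Weierstrass equation over $\overline\Q$ with good reduction
at $\iota_p$. We use the following theorem of Damerell \cite{Damerell} and Katz
\cite[Chapters VI and VIII]{Katz}; see also Bannai and Kobayashi \cite[\S\S2--3]{BK}.

\begin{thm}
\label{thm:katz}
If $f$ has algebraic values, then $e^{\rm alg}(f;i,j)=\pi^j\,\Omega^{-(i+j+1)}e(f;i,j)$ is algebraic.
There are $p$-adic units $\Omega_p,\Omega_p'$ with the following property. For every Schwartz function
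$f^p$ away from $p$ whose values are algebraic integers, there is an integral measure $\mu_{f^p}$ on
$\Z_p^\times\times\Z_p^\times$ such that
\begin{equation}
\label{eqn:katz}
\int\phi(u,v)\,u^iv^j\,d\mu_{f^p}
=\Omega_p^{i+1}\,\Omega_p'^{\,j}\ \iota_p\big(e^{\rm alg}(f^p\otimes\F\phi;i,j)\big)
\end{equation}
for all $i,j\geq0$ and all locally constant $\overline\Q$-valued functions $\phi$.
\end{thm}

This is the two-variable Eisenstein measure, restricted to the units and evaluated at the curve
$\C/\OO$. On the units its $q$-expansions have no constant term, and so no regularization is needed. The
normalizations in the literature differ by factors $c^ic'^j$ with $p$-adic units $c$ and $c'$, which we
have absorbed into $\Omega_p$ and $\Omega_p'$.

\begin{lemma}
\label{lem:katz}
Theorem~\ref{thm:katz} holds with any compact open subset of $\Q_p^\times\times\Q_p^\times$ in place of
$\Z_p^\times\times\Z_p^\times$.
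\end{lemma}

\begin{proof}
It suffices to treat the set $\alpha^{-1}\Z_p^\times\times\bar\alpha\Z_p^\times$ for $\alpha\in K^\times$.
Write $f_\alpha(x)=f(\alpha^{-1}x)$ and $\phi'(u,v)=\phi(\alpha u,\bar\alpha^{-1}v)$. Then
$e(f_\alpha;i,j)=\bar\alpha^j\alpha^{-i-1}e(f;i,j)$ and $(\F\phi)_\alpha=|\alpha|_\p\,\F\phi'$. So the
measure required for $f^p_\alpha$ is the image of $\mu_{f^p}$ under
$(u,v)\mapsto(\alpha^{-1}u,\bar\alpha v)$, divided by $\alpha|\alpha|_\p$. The last number is a
$p$-adic unit.
\end{proof}

\section{Sato--Shintani zeta functions}
\label{sec:zeta}

Throughout this section $a\geq1$ and $b\geq0$ are integers, $k=a+b$, and all test functions are regular.

\subsection{The zeta integral}

\subsubsection{The theta form}
For $x\in V_\C$, regard $y=y(h,x)$ as a function of $h$, and define $N$-forms on $\mathcal H$ by
$$
\varphi(x)=\overline{P(x)}^{\,b}\,P^\vee(y)^{a-1}\,e^{-\langle y,x\rangle}\,dy_1\wedge\dots\wedge dy_N,
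\qquad \theta_\Phi=\sum_{x\in V}\Phi(x)\varphi(x).
$$
The form $\varphi(x)$ is closed, being the pullback of a holomorphic form of top degree on $V^\vee_\C$.
Its contraction with the radial vector field is, up to a constant, the Schwartz form of
\cite[\S2.2]{BCG}. For $\gamma\in\Gamma$ we have $\gamma^*\varphi(\gamma x)=\varphi(x)$, and so
$\gamma^*\theta_{\gamma\Phi}=\theta_\Phi$. Put
$$
m(h)=\min_{x\in S}h(x),\qquad \widehat m(h)=\min_{\xi\in\widehat S}h^\vee(\xi),\qquad
T(h)=\max\big(m(h),\widehat m(h)\big).
$$

\begin{lemma}
\label{lem:theta}
In linear coordinates on $\mathcal H$, each coefficient of $\theta_\Phi$, and each of its derivatives,
is $O(\|h\|^Ce^{-T(h)/2})$ for some $C$.
\end{lemma}

\begin{proof}
Such a function is a sum $\sum_x\Phi(x)q(h,x,\bar x)e^{-h(x)}$ with $q$ a polynomial. Writing
$e^{-h(x)}\leq e^{-m(h)/2}e^{-h(x)/2}$ gives the bound with $m$ in place of $T$. The Fourier transform
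of $qe^{-h}$ is $e^{-4\pi^2h^\vee(\xi)}$ times a polynomial in $h$, $h^{-1}$, $\xi$ and $\bar\xi$. So
Poisson summation gives the bound with $\widehat m$.
\end{proof}

\subsubsection{The integral at infinity}
The tangent vectors to $\X$ at $h_0$ are the forms $h_0(A\,\cdot,\cdot)$, for self-adjoint
$A\in{\rm Lie}\,G(\C)$. The derivative of $y$ along such a vector is $y(h_0,Ax)$. A real basis of the
self-adjoint elements is a complex basis of the Lie algebra, so at $h_0$ the form
$dy_1\wedge\dots\wedge dy_N$ is $\overline{P(x)}$ times a fixed nonzero element. By equivariance there is
a nonzero $G(\C)$-invariant complex $N$-form $\omega$ on $\X$ such that
$dy_1\wedge\dots\wedge dy_N=\overline{P(x)}\det(h)\,\omega$ on $\X$. With (\ref{eqn:kappa}) this gives
\begin{equation}
\label{eqn:restriction}
\varphi(x)|_\X=\kappa^{a-1}\,\overline{P(x)}^{\,k}\,e^{-h(x)}\det(h)^a\,\omega .
\end{equation}
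For nonsingular $x$ put
$$
\gamma(s)=|P(x)|^{2s}\int_\X e^{-h(x)}\det(h)^s\,\omega,\qquad \Omega_G=\gamma(1).
$$

\begin{lemma}
\label{lem:gamma}
The function $\gamma$ does not depend on $x$. It continues meromorphically to $\C$, and is holomorphic
and nonzero at each integer $a\geq1$. Moreover $\kappa^{a-1}\gamma(a)=B_a\Omega_G$, and
$\Omega_G\in\pi^{(N-{\rm rk}\,G)/2}\,\overline\Q{}^\times$.
\end{lemma}

\begin{proof}
Put $h=g^{-1}h_0$ and $z=gx$. Then $|P(z)|^2=\det(h)|P(x)|^2$, and the invariant measure on the open
orbit is Lebesgue measure divided by $|P(z)|^2$. Hence $\gamma(s)$ is a nonzero constant times
$$
\int_{V_\C}e^{-h_0(z)}|P(z)|^{2s-2}\,dz .
$$
This integral is positive for real $s\geq1$, and it continues meromorphically by \cite{Bernstein}. In
$h_0$-orthonormal coordinates we have $P^\vee=\kappa\bar P$, and
$\pi^{-N}\int e^{-|z|^2}|Q(z)|^2dz=\bar Q(\partial)Q$ for any homogeneous polynomial $Q$. Taking
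$Q=P^{a-1}$ gives $\kappa^{a-1}\gamma(a)=B_a\gamma(1)$.

Let $\eta$ be the pullback of $dz_1\wedge\dots\wedge dz_N/P(z)$ under $g\mapsto gx$. It is an invariant
form on $G$, defined over $K$. The product $\Omega_G\int_U\eta$ does not depend on the coordinates on
$V_\C$, so we take them orthonormal. If $\eta$ has the value $c$ on a real basis of the self-adjoint
elements, then $\omega$ has the value $\bar c$ on it, and $\eta$ has the value $i^Nc$ on the
corresponding basis of ${\rm Lie}(U)$. The map $g\mapsto g^{-1}h_0$ has derivative $2$ in the
self-adjoint directions, and $g\mapsto gx$ has degree $|G_x|$. The change of variables above, at $s=1$,
therefore gives
$$
\Omega_G\int_U\eta=\pm\,|G_x|\,(2\pi i)^N .
$$
Finally $\int_U\eta\in\pi^{(N+{\rm rk}\,G)/2}\,\overline\Q{}^\times$, by the formula for the volume of a
compact Lie group \cite{Macdonald}.
\end{proof}

\subsubsection{Unfolding}

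\begin{prop}
\label{prop:unfold}
Let $\Phi$ be regular and $\Gamma$-invariant. Then $Z(s,k,\Phi)$ converges absolutely when
${\rm Re}(s)-k/2$ is large, continues meromorphically to $\C$, and is holomorphic at $s=a$. We have
$$
\int_{\Gamma\backslash\X}\theta_\Phi=B_a\,\Omega_G\,Z(a,k,\Phi).
$$
\end{prop}

\begin{proof}
For $h\in\mathfrak F$ and $t>0$, Lemma~\ref{lem:reduction} gives $T(th)\gg\max(t,t^{-1})\|h\|^\delta$. By
Lemma~\ref{lem:theta}, the integral $I(s)=\int_{\Gamma\backslash\X}\det(h)^s\theta_\Phi$ is entire.
Lemma~\ref{lem:reduction} also gives
$\sum_{x\in S}e^{-th(x)}\ll(1+\|h\|/t)^Ce^{-ct\|h\|^\delta}$ with $c>0$. This is integrable against
$t^{Ns}\,dt/t$ on $\R_{>0}\times\mathfrak F$ when $s$ is large. Since $\Gamma$ acts freely on $S$,
unfolding shows that $\sum_{\Gamma\backslash S}|P(x)|^{-2s}$ converges for large $s$. For such $s$ we may
unfold $I(s)$ as well, and (\ref{eqn:restriction}) gives
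$I(s)=\kappa^{a-1}\gamma(a+s)Z(a+s,k,\Phi)$. Now apply Lemma~\ref{lem:gamma}.
\end{proof}

The proof of convergence uses only that $S$ consists of nonsingular points of a lattice. So it applies to
the series attached to any $\Gamma$-invariant $\Phi$.

\subsection{Deformation of the cycle}

\subsubsection{Families of degenerate forms}
Let $M$ be a manifold with corners. Let $H$ be a family of semidefinite hermitian forms parametrized by
$M$ which is locally a finite sum $H=\sum_j\beta_jh_j$. Here the $\beta_j\geq0$ are smooth functions with
sum $1$, and $h_j$ is a smooth family of semidefinite forms whose kernel is spanned by a fixed
$K$-subspace $W_j\subset V$. We say that $H$ is {\it admissible} for $\Phi$ if, in these local
expressions,
\begin{enumerate}
\item[(A1)] no $W_j$ meets $S$, and
\item[(A2)] if $W\neq0$ is an intersection of some of the $W_j$, then $W^\perp$ does not meet $\widehat S$.
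\end{enumerate}
The empty intersection $W=V$ satisfies (A2), because $\Phi$ is regular. On the open set where $H$ is
definite, pull back $\theta_\Phi$ by $(t,z)\mapsto tH(z)$ and integrate over $t\in\R_{>0}$. This gives an
$(N-1)$-form $E_\Phi[H]$, which we extend by zero to the rest of $M$.

\begin{lemma}
\label{lem:admissible}
If $H$ is admissible for $\Phi$, then $E_\Phi[H]$ is a smooth closed form on $M$.
\end{lemma}

\begin{proof}
We work on a small compact subset of $M$. Consider a point where $H$ is definite. Put $t_j=t\beta_j$, and
number the terms so that $t_1\geq t_2\geq\cdots$. Let $l$ be minimal with $W_1\cap\dots\cap W_l=0$. Then
$t_l>0$, and $\|tH\|\ll\max(t_1,t_l^{-1})$.

By (A1), the image of $S$ in $V/W_1$ lies in a lattice and does not contain $0$. Hence $m(tH)\gg t_1$. On
$W=W_1\cap\dots\cap W_{l-1}\neq0$ the form $tH$ is $O(t_l)$. By (A2), the restrictions to $W$ of the
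elements of $\widehat S$ are nonzero elements of a lattice. Hence $\widehat m(tH)\gg t_l^{-1}$.

Thus $T(tH)\gg\|tH\|$. By Lemma~\ref{lem:theta}, the pullback of $\theta_\Phi$ and all its derivatives
decrease faster than any power of $\|tH\|$. The quantity $\|tH\|$ tends to infinity as $H$ degenerates,
and it is $\gg\max(t,t^{-1})$. So the extension by zero is a smooth closed form on $\R_{>0}\times M$ which
decreases rapidly in $t$ at both ends. Its integral over $t$ is smooth and closed.
\end{proof}

\subsubsection{The cusps}
\label{sec:cusps}
We use the gaps between successive minima, much as the canonical filtration is used by Grayson
\cite{Grayson}. Let $L\subset V$ be a $\Gamma$-stable $\OO$-lattice, and $L^\vee\subset V^\vee$ its
$\OO$-dual. Let $\lambda_i(h)$ be the least $\lambda$ such that $L$ contains $i$ vectors, linearly
independent over $K$, with $h(x)\leq\lambda$. Define $\lambda_i(h^\vee)$ in the same way from $L^\vee$.
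Mahler's transference theorem \cite[Chapter VIII]{Cassels}, applied to the underlying $\Z$-lattices, gives
$\lambda_{i+1}(h)\lambda_{N-i}(h^\vee)\leq C_0$ for a constant $C_0\geq1$. Fix $R$ with $R>C_0$. For
$0\leq j\leq N$ put
\begin{align*}
X_j&=\{h\in X\ :\ \text{no $\lambda_i(h)$ lies in $[R^{4j-1},R^{4j+1}]$}\},\\
W_j(h)&=\text{the $K$-span of }\{x\in L:h(x)\leq R^{4j}\}.
\end{align*}
The sets $X_j$ are open and $\Gamma$-stable, and $W_j$ is locally constant on $X_j$. Clearly
$W_0(h)\subset\dots\subset W_N(h)$.

\begin{lemma}
\label{lem:cusps}
For $h\in X_j$, the space $W_j(h)$ is spanned by vectors of $L$, and $W_j(h)^\perp$ by vectors of
$L^\vee$, whose lengths are bounded independently of $h$. There is a compact subset of $Y$ such that, if
$h\in X_j$ does not lie above it, then $P$ vanishes on $W_j(h)$ and $P^\vee$ vanishes on $W_j(h)^\perp$.
For such $h$ we have $0\neq W_j(h)\neq V$.
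\end{lemma}

\begin{proof}
The space $W_j(h)$ is spanned by vectors $x\in L$ with $h(x)<R^{4j-1}$. Suppose its dimension is $i<N$.
Then $\lambda_{i+1}(h)>R^{4j+1}$, so there are $N-i$ independent vectors $\xi\in L^\vee$ with
$h^\vee(\xi)<C_0R^{-4j-1}$. The numbers $\langle\xi,x\rangle\in\OO$ have absolute value less than $1$, and
hence vanish. So these $\xi$ span $W_j(h)^\perp$.

If $P$ does not vanish on $W_j(h)$, then it is nonzero at a combination of the spanning vectors with
coefficients in $\{0,\dots,N\}$. This is a nonsingular vector of $L$ of bounded length. By
Lemma~\ref{lem:reduction}, this confines $h$ to a compact set modulo $\Gamma$. The same argument applies to
$P^\vee$.
\end{proof}

For each $h$, one of the $N+1$ disjoint intervals $(R^{4j-2},R^{4j+2})$ contains no $\lambda_i(h)$. The
functions $\log\lambda_i$ are Lipschitz, so the $X_j$ cover $X$ with a positive Lebesgue number. Smoothing
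by an invariant kernel gives a $\Gamma$-invariant smooth partition of unity, subordinate to the $X_j$,
with bounded first derivatives. Let $\beta_*:Y\to[0,1]$ be smooth, compactly supported, and equal to $1$
near the compact set of Lemma~\ref{lem:cusps}. Multiplying the partition by $1-\beta_*$, we obtain
functions with $\beta_*+\beta_0+\dots+\beta_N=1$. For a subspace $W$ let
$h_W(x)=\min_{w\in W_\C}h(x+w)$, and put
$$
h'=\beta_*(h)\,h+\sum_{j=0}^N\beta_j(h)\,h_{W_j(h)}\qquad(h\in X).
$$
This family is $\Gamma$-equivariant. Outside the support of $\beta_*$ it is degenerate, since the
$W_j(h)$ which occur are nested and nonzero. So $E_\Phi[h']$ is compactly supported modulo $\Gamma$.

\begin{prop}
\label{prop:cusps}
If $\Phi$ is regular and $\Gamma$-invariant, then
$\int_{\Gamma\backslash\X}\theta_\Phi=\int_YE_\Phi[h']$.
\end{prop}

\begin{proof}
The family $H=(1-\tau)h+\tau h'$ on $X\times[0,1]$ is admissible, by Lemma~\ref{lem:cusps} and the
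regularity of $\Phi$. So $E_\Phi[H]$ is a closed form on $Y\times[0,1]$. It is enough to show that its norm
is integrable, uniformly in $\tau$. Indeed, $Y$ is complete, so we may then apply Stokes' theorem with
cutoff functions of bounded gradient.

Let $h\in\mathfrak F$ be far from $h_0$, and let $W=W_j(h)$ with $\beta_j(h)\neq0$. The set $S$ is stable
under translation by $nL$ for some integer $n\geq1$. By Lemma~\ref{lem:cusps}, the lattice $nL\cap W$ has
bounded covering radius for $h$. Hence for $x\in S$ we have
$h_W(x)\geq m(h)-O(1)\gg\|h\|^\delta$, and so $m(tH)\gg t\|h\|^\delta$.

In the same way, the distance from any $\xi\in\widehat S$ to $W_\C^\perp$, squared, is $\gg\|h\|^\delta$.
This distance is the norm of $\xi|_W$ for the form dual to $h|_W$. Take for $W$ the smallest of the spaces
which occur. On it we have $H=(1-\tau)h$, and so $\widehat m(tH)\gg\|h\|^\delta/(t(1-\tau))$.

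For $\tau<1$ put $t'=\max(t,1/(t(1-\tau)))$. We have shown that $T(tH)\gg t'\|h\|^\delta$. Since
$(1-\tau)h\leq H\leq h$, we also have $\|tH\|\leq t'\|h\|$. The first derivatives of $H$ are $O(\|h\|)$,
because the $\beta_j$ have bounded derivatives and $h\mapsto h_W$ is monotone and homogeneous.
Lemma~\ref{lem:theta} now bounds the pullback of $\theta_\Phi$ by a constant times
$\exp(-c\max(t,t^{-1})\|h\|^\delta)$, with $c>0$. This is integrable on $\R_{>0}\times\mathfrak F$.
\end{proof}

\subsubsection{Choice of linear forms}
\label{sec:forms}
Choose a smooth triangulation of $Y$ and lift it to $X$. We take it so fine that no simplex has two
$\Gamma$-equivalent vertices, and that the closed star of a vertex is contained in $X_j$ whenever it meets
the support of $\beta_j$. Let $X_*$ be the union of the closed $(N-1)$-simplices which meet the support of
$\beta_*$. It is a finite complex modulo $\Gamma$. A {\it boundary simplex} is a simplex of $X_*$ which is
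a face of a simplex outside $X_*$. On such a simplex $\beta_*=0$.

For a boundary vertex $w$, let $j$ be the largest index such that the support of $\beta_j$ meets the closed
star of $w$. Let $W_w$ be the constant value of $W_j$ on that star. For a simplex $\sigma$ of $X_*$, let
$\mathcal B_\sigma$ consist of $0$ and of the spaces $W_j^\perp\subset V^\vee$, for those $j$ such that
the support of $\beta_j$ meets $\sigma$.

\begin{prop}
\label{prop:forms}
There are locally constant maps $\ell_w:\U\to V^\vee$, indexed by the vertices of $X_*$, such that
$\ell_{\gamma w}(\gamma z)=\gamma\ell_w(z)$ for $\gamma\in\Gamma$, and such that the following hold at
every point $z=(u,v)$ of $\U$.
\begin{enumerate}
\item $\langle\ell_w(z),v\rangle\neq0$.
\item If $w$ is a boundary vertex, then $\ell_w(z)\in W_w^\perp$.
\item Let $I$ be a set of vertices of a simplex $\sigma$ of $X_*$, and let $B\in\mathcal B_\sigma$. Then
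either $B+\sum_{w\in I}K\ell_w(z)$ is all of $V^\vee$, or its $K_\p$-span does not contain $u$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\Gamma$ acts freely on the vertices, with finitely many orbits. We treat one orbit at a time,
keeping (3) true for all sets $I$ of vertices already treated. It suffices to find a suitable value
$\ell_w(z)$ for one vertex $w$ of the orbit and for each single point $z$. Indeed, the conditions are open
in $z$ and $\U$ is compact and totally disconnected, so we can then choose $\ell_w$ locally constant. We
extend to the orbit by equivariance, which causes no conflict because a simplex meets the orbit at most
once.

We begin with the boundary vertices. Since $P$ vanishes on $W_w$ and $P(v)\neq0$, some
$\ell\in W_w^\perp$ satisfies (1). At this stage (3) is automatic. For the spaces $W_j$ involved are nested
on $\sigma$, so the sum in (3) is zero or is contained in one $W_j^\perp$. On that space $P^\vee$ vanishes,
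whereas $P^\vee(u)\neq0$.

Now let $w$ be any other vertex. Consider the finitely many sums $B'$ as in (3), formed from a simplex
containing $w$ and from vertices already treated. Since $K$ is infinite, there is an $\ell\in V^\vee$ which
satisfies (1) and lies outside $B'_\p+K_\p u$ whenever this is a proper subspace of $V^\vee_\p$. In that
case $u\notin B'_\p$, and hence $u\notin B'_\p+K_\p\ell$. In the remaining case $B'$ has codimension at
most one, so $B'+K\ell$ is either $B'$ or $V^\vee$. Thus (3) is preserved.
\end{proof}

\subsubsection{The formula for a critical value}
Let $\Sigma$ be a set of representatives for the $(N-1)$-simplices of $X_*$ modulo $\Gamma$. For
$\sigma\in\Sigma$, order its vertices as $w_1,\dots,w_N$. For a tuple $\ell=(\ell_1,\dots,\ell_N)$ in
$V^\vee$, put
$$
\U_{\sigma,\ell}=\{z\in\U\ :\ \ell_{w_i}(z)=\ell_i\ \text{ for all }i\}.
$$
For each $\sigma$, these sets form a finite partition of $\U$ into compact open subsets. If $\ell$ is a
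basis of $V^\vee$, let $C(\ell)\subset\mathcal H$ be the cone of the forms $\sum t_i|\ell_i|^2$ with
$t_i>0$, oriented by $dt_1\wedge\dots\wedge dt_N$.

\begin{thm}
\label{thm:identity}
There are signs $\epsilon_\sigma$ such that, for all $\Gamma$-invariant locally constant $\phi$ and all
$a\geq1$ and $b\geq0$,
$$
B_a\,\Omega_G\,Z(a,a+b,\Phi_\phi)\ =\ \sum_{\sigma\in\Sigma}\ \sum_{\ell\ \rm a\ basis}
\epsilon_\sigma\int_{C(\ell)}\theta_{\Phi_{\sigma,\ell}},
$$
where $\Phi_{\sigma,\ell}=\Phi^p\otimes\F(\phi\cdot1_{\U_{\sigma,\ell}})$.
\end{thm}

\begin{proof}
Let $\sigma$ be any simplex of $X_*$, with barycentric coordinates $s_w$. Partition $\U$ into compact open
sets $\U'$ on which the maps $\ell_w$, for $w\in\sigma$, are constant. For each piece consider the family
$$
H_{\U'}=(1-\tau)h'+\tau\sum_{w\in\sigma}s_w|\ell_w|^2\qquad\text{on }\sigma\times[0,1].
$$
It is admissible for $\Phi_{\phi1_{\U'}}$. Indeed, in view of (\ref{eqn:support}), condition (A1) follows
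from Lemma~\ref{lem:cusps} and Proposition~\ref{prop:forms}(1), and condition (A2) from
Proposition~\ref{prop:forms}(3). So by Lemma~\ref{lem:admissible},
$$
E_\sigma=\sum_{\U'}E_{\Phi_{\phi1_{\U'}}}[H_{\U'}]
$$
is a smooth closed form on $\sigma\times[0,1]$. It is unchanged when the partition is refined, and hence
the forms $E_\sigma$ are compatible with restriction to faces. They are permuted by $\Gamma$, because
$\phi$ and $\Phi^p$ are invariant and the $\ell_w$ are equivariant.

If $\sigma$ is a boundary simplex, then $E_\sigma=0$. To see this, take $h\in\sigma$, and let $j$ be minimal
with $\beta_j(h)\neq0$. The nonzero space $W_j(h)$ lies in the kernel of $h'$. It is contained in $W_w$ for
every vertex $w$ of $\sigma$, so it is killed by $\ell_w$. Thus $H_{\U'}$ is degenerate on all of
$\sigma\times[0,1]$.

Apply Stokes' theorem on $\sigma\times[0,1]$, and sum over $\sigma\in\Sigma$. The interior faces cancel in
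pairs, and the boundary faces contribute nothing. At $\tau=0$ we obtain $\int_YE_{\Phi_\phi}[h']$, which is
the left hand side of the theorem by Propositions~\ref{prop:unfold} and \ref{prop:cusps}. At $\tau=1$ the
family is degenerate unless $\ell$ is a basis. If $\ell$ is a basis, the substitution $t_i=ts_{w_i}$ gives
the integral over $C(\ell)$, with a sign which depends only on the ordering of the vertices of $\sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:measure}}
It remains to interpolate each term in Theorem~\ref{thm:identity}. Let $\ell$ be a basis of $V^\vee$. We use
the coordinates $u=\sum u_i\ell_i$ on $V^\vee_\p$ and $v_i=\langle\ell_i,v\rangle$ on $V_{\pb}$.

\begin{prop}
\label{prop:cone}
Let $\U'\subset\U$ be a compact open set on which no $u_i$ and no $v_i$ vanishes. There is an integral
measure $\mu_\ell$ on $\U'$ with the following property. For all locally constant
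$\phi:\U'\to\overline\Q$, and all $a\geq1$ and $b\geq0$, the number
$J=\pi^{Nb}\Omega^{-N(a+b)}\int_{C(\ell)}\theta_{\Phi_\phi}$ is algebraic, and
$$
\int_{\U'}\phi(u,v)\,P^\vee(u)^{a-1}P(v)^b\,d\mu_\ell=\Omega_p^{Na}\,\Omega_p'^{\,Nb}\,\iota_p(J).
$$
\end{prop}

\begin{proof}
Put $x_i=\langle\ell_i,x\rangle$. In these coordinates $\Phi^p$ is a finite sum of products
$f_1^p\otimes\dots\otimes f_N^p$ of functions whose values are algebraic integers. By linearity we may
assume that it is one such product. Using Lemma~\ref{lem:katz}, define
$$
\mu_\ell=\det(\ell)\,|\det(\ell)|_\p\ \big(\mu_{f_1^p}\times\dots\times\mu_{f_N^p}\big)\big|_{\U'}.
$$
The scalar factor is a $p$-adic unit, so $\mu_\ell$ is integral.

To check the formula, we may assume that $\phi=\prod\phi_i(u_i,v_i)$. Then
$\Phi_\phi=|\det(\ell)|_\p\,f_1\otimes\dots\otimes f_N$, with $f_i=f_i^p\otimes\F\phi_i$. Expand
$$
P^\vee\Big(\sum u_i\ell_i\Big)^{a-1}=\sum_{\bf i}q_{\bf i}u^{\bf i},\qquad
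P(x)^b=\sum_{\bf j}r_{\bf j}x^{\bf j},
$$
where $q_{\bf i},r_{\bf j}\in K$, and the multi-indices satisfy $|{\bf i}|=N(a-1)$ and $|{\bf j}|=Nb$. On
$C(\ell)$ we have $y=\sum t_i\bar x_i\ell_i$, and so
$dy_1\wedge\dots\wedge dy_N=\det(\ell)\,\bar x_1\cdots\bar x_N\,dt_1\wedge\dots\wedge dt_N$. The theta
series therefore splits into products of series in one variable, and
$$
\int_{C(\ell)}\theta_{\Phi_\phi}=\det(\ell)\,|\det(\ell)|_\p
\sum_{{\bf i},{\bf j}}q_{\bf i}\,\bar r_{\bf j}\prod_{n=1}^Ne(f_n;i_n,j_n).
$$
Now $\iota_p(q_{\bf i})$ and $\iota_p(\bar r_{\bf j})$ are the coefficients of $P^\vee(u)^{a-1}$ over
$K_\p$ and of $P(v)^b$ over $K_{\pb}$. The proposition follows from Theorem~\ref{thm:katz} and
(\ref{eqn:katz}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Holomorphy at $s=a$ is part of Proposition~\ref{prop:unfold}. Let $\ell$ be a basis. On $\U_{\sigma,\ell}$
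no $v_i$ vanishes, by Proposition~\ref{prop:forms}(1). No $u_i$ vanishes either, by
Proposition~\ref{prop:forms}(3) with $B=0$ and with $I$ the set of all vertices of $\sigma$ but one. Let
$\mu_{\sigma,\ell}$ be the measure on $\U_{\sigma,\ell}$ given by Proposition~\ref{prop:cone}, extended by
zero, and put
$$
\mu=\sum_{\sigma\in\Sigma}\ \sum_{\ell\ \rm a\ basis}\epsilon_\sigma\,\mu_{\sigma,\ell}.
$$
This is a finite sum of integral measures. The choices made in \ref{sec:cusps} and \ref{sec:forms} do not
involve $\phi$, $a$ or $b$. So Theorem~\ref{thm:identity} shows that $\mu$ has the required property.
\end{proof}

\section{Twisted zeta functions}
\label{sec:twists}

\subsection{A Gauss sum}
\label{sec:gauss}
We must compare $\Phi_\nu$ with the test functions of Theorem~\ref{thm:measure}. The two lemmas below are
known: the first belongs to Sato's theory, and the second is a case of the theorem of Cluckers and
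Herremans \cite{CH}. We include the short proofs. Put $\Psi={\rm grad}\log P^\vee$ and
$\Psi'={\rm grad}\log P$.

\begin{lemma}
\label{lem:gradient}
The maps $\Psi$ and $\Psi'$ are mutually inverse isomorphisms between the open orbits of $V^\vee$ and $V$.
There are $c_1,c_2\in K^\times$ with
$$
P(\Psi(u))\,P^\vee(u)=c_1,\qquad \det(d\Psi(u))\,P^\vee(u)^2=c_2 .
$$
\end{lemma}

\begin{proof}
Both maps are $G$-equivariant. Use $h_0$-orthonormal coordinates, and let $u$ have minimal length on the
set $\{|P^\vee|=1\}$. Then $\Psi(u)$ is a nonzero multiple of $\bar u$, which is nonsingular by
(\ref{eqn:kappa}). So $\Psi$ maps one open orbit onto the other. Differentiating the relative invariance of
$P$ and $P^\vee$ gives
$$
\langle\Psi'(x),Ax\rangle={\rm tr}(A)=\langle u,A\Psi(u)\rangle\qquad(A\in{\rm Lie}(G)).
$$
Taking $x=\Psi(u)$ we get $\Psi'(\Psi(u))=u$. The two products in the lemma are nonzero and invariant, and
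hence constant.
\end{proof}

We call a split prime $p\geq5$ {\it good} if $L\otimes\Z_p=(\OO\otimes\Z_p)^N$, the coefficients of $P$ and
$P^\vee$ are integral at $p$, and $c_1$ and $c_2$ are units at $p$. Let $p$ be good. Let $\V_\p$, $\V_{\pb}$
and $\V_\p^\vee$ be the sets of integral points of $V_\p$, $V_{\pb}$ and $V^\vee_\p$ at which $P$ or
$P^\vee$ is a unit. They are stable under $\Gamma$. The maps $\Psi$ and $\Psi'$ are inverse bijections
between $\V^\vee_\p$ and $\V_\p$, and they are compatible with reduction modulo $p$.

\begin{lemma}
\label{lem:gauss}
Let $\nu_1$ have conductor $p^m$ with $m\geq2$. There is an algebraic number $g(\nu_1)\neq0$ such that
$$
\int_{\V^\vee_\p}\nu_1^{-1}(P^\vee(u))\,\psi_\p(p^{-m}\langle u,x\rangle)\,du=
\begin{cases}g(\nu_1)\,\nu_1(P(x))&\text{if }x\in\V_\p,\\ 0&\text{otherwise.}\end{cases}
$$
\end{lemma}

\begin{proof}
The integral vanishes unless $x$ is integral. There is a unit $c$ such that
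$\nu_1^{-1}(z)=\psi_\p(p^{-m}c\log z)$ for $z\in1+p\Z_p$. For integral $w$, replacing $u$ by $u+p^{m-1}w$
multiplies the integrand by $\psi_\p(p^{-1}\langle w,c\Psi(u)+x\rangle)$. So a residue class modulo $p$
contributes only if $\Psi(u)\equiv-x/c$ on it. There is no such class unless $x\in\V_\p$. In that case there
is exactly one, namely the class of $u_x=\Psi'(-x/c)$.

The point $u_x$ is a critical point of $c\log P^\vee(u)+\langle u,x\rangle$. Since $p\geq5$, the increment
of this function at $u_x+pw$ is $p^2(q(w)+p\,r(w))$, where $q$ is the quadratic form with Hessian
$c\,d\Psi(u_x)$, and $r$ is a convergent integral power series of order at least $3$. By the $p$-adic Morse
lemma, the integral equals
$$
\nu_1^{-1}(P^\vee(u_x))\ \psi_\p(p^{-m}\langle u_x,x\rangle)\
p^{-N}\int_{\Z_p^N}\psi_\p(p^{2-m}q(w))\,dw .
$$
We have $P^\vee(u_x)=c_1(-c)^N/P(x)$, and $\langle u_x,x\rangle=-cN$ by Euler's identity. The form $q$ is
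unimodular, and by Lemma~\ref{lem:gradient} its discriminant modulo squares does not depend on $x$. So the
last integral is a nonzero quadratic Gauss sum which does not depend on $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twists}}
Take $\U=\V^\vee_\p\times\V_{\pb}$ and $\phi_\nu(u,v)=\nu_1^{-1}(P^\vee(u))\,\nu_2(P(v))$. Suppose that
$\nu_1$ has conductor $p^m$ with $m\geq2$. Let $\alpha\in K^\times$ have valuation $m$ at $\p$ and valuation
$0$ at $\pb$. By Lemma~\ref{lem:gauss}, the function $x\mapsto\Phi_\nu(\alpha x)$ is a nonzero algebraic
multiple of $\Phi^p(\alpha\,\cdot)\otimes\F\phi_\nu$. Dilating a test function by $\alpha$ multiplies
$Z(s,k,\cdot)$ by $\bar\alpha^{-Nk}|\alpha|^{2Ns}$.

Some power $\p^{n_0}$ has a generator $\varpi$ with $\Phi^p(\varpi\,\cdot)=\Phi^p$. So we may choose the
elements $\alpha$ in such a way that $\Phi^p(\alpha\,\cdot)$ depends only on the class $j$ of $m$ modulo
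$n_0$. Apply Theorem~\ref{thm:measure} to each of these $n_0$ functions, and push the measures forward by
$(P^\vee,P)$. We obtain integral measures $\mu_j$ on $\Z_p^\times\times\Z_p^\times$ with the following
property. If $\nu_1$ has conductor $p^m$, with $m\geq2$ and $m\equiv j\pmod{n_0}$, then
$Z(s,a+b,\Phi_\nu)$ is holomorphic at $s=a$, we have
\begin{equation}
\label{eqn:period}
Z(a,a+b,\Phi_\nu)\in\Omega^{N(a+b)}\,\pi^{-Nb-(N-{\rm rk}\,G)/2}\ \overline\Q,
\end{equation}
and
\begin{equation}
\label{eqn:criterion}
Z(a,a+b,\Phi_\nu)=0\iff\int\nu_1^{-1}(z_1)\,\nu_2(z_2)\,z_1^{a-1}z_2^b\,d\mu_j=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:twists}]
Put $e=0$ in case (1) and $e=1$ in case (2), so that the twist is $(\nu_1\rho,\nu_2\rho^e)$. For
$z\in\Z_p^\times$ write $z=[z]\langle z\rangle$, where $[z]$ is a root of unity and
$\langle z\rangle\in1+p\Z_p$. Let $\mu_j'$ be the image of the measure
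$\nu_1^{-1}(z_1)\nu_2(z_2)z_1^{a-1}z_2^b\,\mu_j$ under the map $w=\langle z_1z_2^{-e}\rangle$.

Suppose that infinitely many of the twisted values vanish. By (\ref{eqn:criterion}), there is a $j$ such
that $\int\rho^{-1}d\mu_j'=0$ for infinitely many $\rho$. The measure $\mu_j'$ takes its values in a
complete discrete valuation ring, so the Weierstrass preparation theorem gives $\mu_j'=0$.

In case (1) let $t$ be a large multiple of $p-1$, and in case (2) let $t=b$. Integrate $\rho^{-1}(w)w^t$
against $\mu'_j$, and apply (\ref{eqn:criterion}) to the pair $(a+t,b-et)$. This pair lies in the region of
absolute convergence. For $D\in K^\times$ which is a unit at $p$, put
$$
n(D)=\sum_{x\in\Gamma\backslash V,\ P(x)=D}\Phi_\nu(x),\qquad
c(D)=n(D)\,[D\bar D^e]^t\,\bar D^{\,b-et}D^{-a-t}.
$$
We find that $\sum_D|c(D)|<\infty$, and that
$$
\sum_Dc(D)\,\rho(D\bar D^e)=0
$$
for every $\rho$ of conductor $p^m$, provided that $m$ is large and $m\equiv j\pmod{n_0}$.

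Fix $z\in1+p\Z_p$, and let $C_m$ be the sum of the $c(D)$ over those $D$ with
$\langle D\bar D^e\rangle\equiv z\pmod{p^m}$. Multiplying the last equation by $\rho(z)^{-1}$ and summing
over the characters of conductor $p^m$ gives $pC_m=C_{m-1}$. Letting $m$ tend to infinity in its class, we
obtain
\begin{equation}
\label{eqn:fibre}
\sum_{\langle D\bar D^e\rangle=z}c(D)=0 .
\end{equation}
In case (1), the set of $D$ in (\ref{eqn:fibre}) is empty or is an orbit of the group of roots of unity of
$K$. The order of this group divides $p-1$, so $D^t$ and $|D|$ are constant on the set. In case (2), the set
consists of the $D$ with a given norm. In both cases, therefore, $|D|$ is constant on it, and $c(D)$ is a
fixed nonzero multiple of $n(D)\bar D^k$. So (\ref{eqn:fibre}), for all $z$, shows that every coefficient of
the Dirichlet series
$$
Z(s,k,\Phi_\nu)=\sum_Dn(D)\,\bar D^k\,|D|^{-2s}
$$
is zero. This contradicts the hypothesis.
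\end{proof}

\section{Rings of rank three, four and five}
\label{sec:rings}

\subsection{The three spaces}
\label{sec:spaces}
For $n=3,4,5$, let $G_n$ be the image in ${\rm GL}(V_n)$ of the group in the following table. In the first
row the action is twisted by $\det^{-1}$.
$$
\begin{array}{c|c|c|c|c}
n&\text{group}&V_n&\dim V_n=\dim G_n&{\rm rk}\,G_n\\ \hline
3&{\rm GL}_2&{\rm Sym}^3(2)&4&2\\
4&{\rm GL}_2\times{\rm GL}_3&2\otimes{\rm Sym}^2(3)&12&4\\
5&{\rm GL}_4\times{\rm GL}_5&4\otimes\wedge^2(5)&40&8
\end{array}
$$
Each $G_n$ contains the scalars and has an open orbit, with stabilizer the symmetric group on $n$ letters
(Wright and Yukie \cite{WY}). The discriminant is an integral relative invariant of degree $\dim V_n$. The
orbits on $V_3(\Z)$ correspond to cubic rings, by the theorem of Delone and Faddeev. The orbits on
$V_4(\Z)$ and $V_5(\Z)$ correspond to quartic and quintic rings together with a resolvent, by the theorems
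of Bhargava \cite{Bh3}, \cite{Bh4}. These correspondences preserve discriminants. In particular, the ring
$\Z^n$ gives a point of $V_n(\Z)$ of discriminant $1$. We let $\Gamma_n$ be the image in $G_n(F)$ of the
$\OO_F$-points of the group in the table.

\subsection{Proof of Theorem~\ref{thm:rings}}

\begin{proof}
Let $(G,V)$ be the restriction of scalars of $(G_n,V_n)$ from $F$ to $K$. It satisfies the assumptions of
\S\ref{sec:intro}, with $P=N_{F/K}\circ{\rm Disc}$. Take $L=V_n(\OO_F)$, and let $\Gamma$ be a torsion-free
subgroup of finite index in $\Gamma_n$ which is contained in ${\rm SL}(V)$. Let $p$ be good; this condition
does not involve $\chi$.

For $D\in\OO$ prime to $p$ and to the conductor of $\chi$, we can write
$$
\chi((D))=\chi_0(D)\,\nu_1(D_\p)\,\nu_2(D_{\pb})\,\bar D^k,
$$
where $\chi_0$ is a Dirichlet character modulo the prime-to-$p$ part of the conductor. Let $\Phi^p$ be the
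function $\chi_0\circ P$ on the completion of $L$ away from $p$, extended by zero. A $\Gamma_n$-orbit of
nonsingular points splits into $[\Gamma_n:\Gamma]/|{\rm Stab}(x)|$ orbits of $\Gamma$, and so
$$
[\Gamma_n:\Gamma]\ \zeta_n(s,\chi,\rho)=Z(s,k,\Phi_{(\nu_1\rho,\,\nu_2)}).
$$
The first coefficient of $\zeta_n(s,\chi,1)$ is the sum of $1/|{\rm Stab}(x)|$ over the orbits whose
discriminant is a unit. By \ref{sec:spaces} it is positive. So Theorem~\ref{thm:twists}(1) applies, and
$\zeta_n(a,\chi,\rho)\neq0$ for all but finitely many $\rho$. By a theorem of Chudnovsky
\cite{Chudnovsky}, the numbers $\Omega$ and $\pi$ are algebraically independent. The transcendence now
follows from (\ref{eqn:period}).
\end{proof}

\subsection{A comparison with Hecke $L$-functions}
The normalizations in Theorem~\ref{thm:measure} can be tested on a space whose zeta function has an Euler
product. Suppose that $K$ has class number one. Let $G={\rm GL}_2$ act on the $2\times2$ matrices by left
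multiplication, so that $N=4$ and $P=P^\vee=\det^2$. Counting sublattices of $\OO^2$ shows that, for the
standard lattice, $Z(a,a+b,\Phi)$ is a rational multiple of
$$
\Big(\sum_{\alpha\neq0}\frac{\bar\alpha^{2b}}{\alpha^{2a}}\Big)
\Big(\sum_{\alpha\neq0}\frac{\bar\alpha^{2b+1}}{\alpha^{2a-1}}\Big).
$$
In Theorem~\ref{thm:katz} the two factors are normalized, together, by
$(2a-1)!\,(2a-2)!\,\pi^{4b+1}\Omega^{-4(a+b)}$. On the other hand, Cayley's identity
$\det(\partial)\det^s=s(s+1)\det^{s-1}$ gives $B_a=(2a-1)!\,(2a-2)!$, and Lemma~\ref{lem:gamma} gives
$\Omega_G\in\pi\,\overline\Q{}^\times$. So the two normalizations agree, up to a constant which does not
depend on $a$ or $b$.

\end{document}
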